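# The optimal mechanism for selling any number of uniformly valued items

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the revenue-maximizing mechanism for selling $n$ items to one additive buyer with independent values uniform on $[0,1]$, for every $n$. It was previously known only for $n\le 6$. The optimal mechanism is unique, its prices are given by a recursion of volume equations, and it randomizes over at most one item. The same holds for every power law $F(x)=x^\alpha$ with $\alpha\ge1$. We deduce that the Straight-Jacket Auction of Giannakopoulos and Koutsoupias is optimal among all mechanisms whenever its prices are submodular. By a computation of Joswig, Klimm and Spitz, this covers all $n\le12$. We do not prove submodularity for larger $n$.

## 1. Introduction

A seller offers $n$ items to one buyer with additive values $x_1,\dots,x_n$. The values are independent, with distribution function $F$ on $[0,1]$. A mechanism assigns to each report a vector of allocation probabilities and a payment. It must be incentive compatible and individually rational. The problem is to maximize the expected payment.

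### 1.1 Previous results

The uniform distribution is the canonical case. Myerson [My] solved $n=1$. Manelli and Vincent [MV] solved $n=2,3$; see also Pavlov [Pa].

Giannakopoulos and Koutsoupias [GK1] defined a deterministic mechanism, the Straight-Jacket Auction (SJA). They proved it optimal for $n\le6$ and conjectured that it is optimal for all $n$. Joswig, Klimm and Spitz [JKS] showed by computer algebra that SJA exists, with submodular prices, for $n\le12$. They also proved it optimal within a restricted class of deterministic mechanisms, under a technical condition. Numerical evidence for the conjecture appears in [DF+].

Daskalakis, Deckelbaum and Tzamos [DDT] characterize optimality by stochastic dominance conditions, which must be verified separately in each instance. To our knowledge, the optimal mechanism for uniform values has not been determined for any $n\ge7$. For power laws with $\alpha>1$, the two-item case is solved in [GK2].

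### 1.2 New results

Throughout,
$$F(x)=x^\alpha,\qquad \alpha\ge1,\qquad N=n+1/\alpha .$$
The uniform case is $\alpha=1$, $N=n+1$.

For $q\in[0,1]$, the *offer* $(k,q)$ gives the buyer $k$ items of her choice, and one further item of her choice with probability $q$. We define prices $p_{k,q}$ recursively.

Let $1\le k\le n$ and $0\le s<s_k:=F^{-1}(1-k/N)$. Consider an auxiliary buyer with only $k$ items, whose values are drawn independently from $F$ conditioned on $[s,1]$. She may take any offer $(j,q)$ with $1\le j<k$ at price $p_{j,q}$, or all $k$ items at price $P$. Let $P_k(s)$ be the value of $P$ for which
$$\Pr[\text{some such purchase gives her nonnegative utility}]=\frac{k}{N(1-F(s))}.\tag{1}$$
Then put
$$p_{k,q}=\sup_{0\le s<s_k}\{P_k(s)+qs\}.\tag{2}$$

**Theorem 1.** Let $n\ge1$ and $\alpha\ge1$.

(a) Equation (1) always has exactly one solution.

(b) The following menu maximizes revenue among all mechanisms, including randomized ones:

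- nothing, at price $0$;
- the offer $(k,q)$ at price $p_{k,q}$, for $1\le k<n$ and $0\le q\le1$;
- all $n$ items at price $P_n(0)$.

(c) Every optimal mechanism has the same utility function as this menu, and hence the same allocation and payment almost everywhere.

For example, when $\alpha=1$ the recursion starts with $P_1(0)=1-\frac1{n+1}$ and $P_2(0)=2-\frac{2+\sqrt2}{n+1}$. For $n=2$ these are the known prices $2/3$ and $(4-\sqrt2)/3$.

Our second theorem says exactly when the lotteries go unused. Write $X_j$ for the sum of the $j$ largest values. For a schedule $p$ that charges $p_j$ for any $j$ items, let
$$Z_r(p)=\Pr[X_j<p_j\text{ for all }1\le j\le r],$$
computed with $r$ independent values from $F$.

For $\alpha=1$, SJA is defined by solving $Z_r(p)=1-r/N$ successively for $r=1,\dots,n$ [GK1]. Replacing each $p_r$ by $\min_{i\ge r}p_i$ does not change the buyer's utility, and it yields a schedule with
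$$0=p_0\le p_1\le\dots\le p_n,\qquad Z_r(p)\le1-\frac rN,\ \text{ with equality if }r=n\text{ or }p_r<p_{r+1}.\tag{S}$$
Such a schedule is *submodular* if $p_{r+1}-p_r\le p_r-p_{r-1}$ for $1\le r<n$.

**Theorem 2.** Let $n\ge1$ and $\alpha\ge1$. Every submodular schedule satisfying (S) is optimal among all mechanisms. Conversely, if some deterministic mechanism is optimal, then its utility function is that of a submodular schedule satisfying (S).

**Corollary.** For uniform values, SJA is optimal for every $n$ for which it exists with submodular prices. By [JKS], it is therefore optimal for all $n\le12$.

The last sentence is the only statement in this paper that relies on a computer calculation.

**What is not proved.** Theorem 1 determines the optimal mechanism unconditionally. For $n\ge13$ we do not prove that its lotteries go unused, so we do not prove the conjecture of [GK1] in full. Theorem 2 reduces it to the existence of submodular SJA prices.

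### 1.3 Method

The strategy comes from Metya, Leong and Soh [MLS], who study optimal convex regularizers. They expose a hidden convexity under Minkowski interpolation. They then certify that the $\ell_1$-ball is optimal by comparing two measures on each facet. The comparison is proved by symmetrizing, conditioning on the smallest coordinate, and inducting on the dimension.

We apply this scheme to the regions where the buyer takes a fixed bundle, splitting off the smallest coordinates in (4) below. In [MLS] the induction closes because the slices of a simplex are homothetic. Our slices are not homothetic, and we use the Minkowski convexity of a Cheeger constant instead (Lemma 3). No theorem of [MLS] is needed.

The deficiency of a set, and the use of sections of a set of maximal deficiency, come from [GK1].

## 2. Reduction to geometry

The utility function $u$ of a mechanism is nonnegative and convex, and its gradient equals the allocation almost everywhere [Ro]. Its revenue is
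$$\operatorname{Rev}(u)=\mathbb E[x\cdot\nabla u-u].$$
We optimize over the larger class $\mathcal U$ of Lipschitz functions $u\ge0$ on $[0,1]^n$ with $\partial_iu\le1$ for all $i$.

Put $y_i=N(1-F(x_i))$, which is uniform on $[0,N]$. Then $x_i=1-g(y_i)$, where
$$g(y)=1-(1-y/N)^{1/\alpha}.$$
The function $g$ is continuous, convex and strictly increasing, with $g(0)=0$ and $g(N)=1$. For a vector $z$, write $G(z)=\sum_i g(z_i)$, and write $z_{(1)}\le z_{(2)}\le\cdots$ for its ordered coordinates.

On $\mathbb R_+^k=[0,\infty)^k$ define the signed measure
$$\mu_k=\mathrm{Leb}_k-\sum_{i=1}^k\mathrm{Leb}_{k-1}\big|_{\{z_i=0\}},$$
where $\mathrm{Leb}_0$ is a unit mass. Integration by parts gives
$$\operatorname{Rev}(u)=\alpha\sum_i\mathbb E[u\mid x_i=1]-(n\alpha+1)\,\mathbb E u=-\alpha N^{1-n}\int_{[0,N]^n}u\,d\mu_n,\tag{3}$$
where in the last integral $u$ is regarded as a function of $y$.

A *down-set* is a bounded set $A\subseteq\mathbb R^k_+$ such that $0\le z'\le z\in A$ implies $z'\in A$. Down-sets have null boundary, so they are measurable. Let $|A|$ be the volume of $A$, and let $|\pi_iA|$ be the $(k-1)$-dimensional volume of $A\cap\{z_i=0\}$. With $\operatorname{per}A=\sum_i|\pi_iA|$, we have
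$$\mu_k(A)=|A|-\operatorname{per}A .$$
Up to scaling, this is the deficiency of [GK1].

For $|\mu_k|$-almost every point, the coordinates are distinct, so only the smallest can vanish. Hence for $1\le j<k$,
$$\int f\,d\mu_k=\sum_{|J|=j}\ \int_{w\in(0,\infty)^{J^c}}\ \int_{v\in[0,\min w]^J}f(v,w)\,d\mu_j(v)\,dw.\tag{4}$$
Whenever we use (4), we write $t=\min w$.

A set is *symmetric* if it is invariant under permutations of coordinates. For a symmetric set $E$ we distinguish the *section*
$$E_w=\{v\in\mathbb R_+^j:(v,w)\in E\}$$
from the *$j$-fibre* $E_w\cap[0,t]^j$.

## 3. Convexity of the Cheeger constant

For $1\le k\le n$ and $0<m\le N$, let
$$K_k(m,L)=\{z\in[0,m]^k:G(z)\le L\}.$$
For $L>0$, let $h_k(m,L)$ be the infimum of $\operatorname{per}A/|A|$ over down-sets $A\subseteq K_k(m,L)$ of positive volume.

**Lemma 3.** The function $h_k$ is convex on $(0,N]\times(0,\infty)$.

The analogue for Euclidean perimeter follows from [CCS]. We give a direct proof by repeated water-filling, a procedure similar to load balancing for densest subgraphs [BG+].

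*Proof.* Write $\theta=(m,L)$ and
$$\Omega_\theta=\{z\in[0,m)^k:G(z)<L\}.$$
Intersecting a down-set in $K_k(\theta)$ with $\Omega_\theta$ preserves its volume and does not increase its perimeter. So $h_k(\theta)$ may be computed in $\Omega_\theta$. The set $\Omega=\{(z,\theta):z\in\Omega_\theta\}$ is convex.

Let $V:\Omega\to[0,\infty)$ be jointly convex and nondecreasing in $z$. Fix $i$. On each maximal segment $I$ of $\Omega_\theta$ in direction $i$, define the level $\ell=\ell(z_{-i},\theta)$ by
$$\int_I(\ell-V)_+\,dz_i=1,$$
and put $T_iV=\max(V,\ell)$.

The level is nondecreasing in $z_{-i}$, because increasing $z_{-i}$ shrinks $I$ and raises $V$.

The level is also convex in $(z_{-i},\theta)$. Indeed, the planar convex set $\{(z_i,r):z_i\in I,\ V\le r\le\ell\}$ has area $1$. By the Brunn–Minkowski inequality, a convex combination of two such sets has area at least $1$. By convexity of $\Omega$ and $V$, this combination lies above the graph of $V$ on the intermediate segment, and below the same combination of the two levels. So the intermediate level is at most that combination.

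Thus $T_iV$ is again jointly convex and nondecreasing in $z$. Put $V_0=0$ and $V_{r+1}=T_k\cdots T_1V_r$. It suffices to prove
$$h_k(\theta)=\lim_{r\to\infty}V_r(0,\theta)/r .$$

Fix $\theta$ and write $h=h_k(\theta)$. For a down-set $A\subseteq\Omega_\theta$, each application of $T_i$ adds at most $|\pi_iA|$ to the integral over $A$. Therefore
$$V_r(0)|A|\le\int_AV_r\le r\operatorname{per}A,\tag{5}$$
which gives $V_r(0)\le rh$.

For the lower bound, fix $\eta>0$ and put $I_r=\int_{\Omega_\theta}e^{-\eta V_r}$. We have
$$e^{-\eta V}-e^{-\eta\max(V,\ell)}\ge\eta e^{-\eta\ell}(\ell-V)_+ .$$
So filling one segment lowers the integral of $e^{-\eta V}$ along it by at least $\eta e^{-\eta\ell}$. The level $\ell$ is the new value at the endpoint $z_i=0$, and later fillings only raise that value. Hence
$$I_r-I_{r+1}\ge\eta\sum_i\int_{\Omega_\theta\cap\{z_i=0\}}e^{-\eta V_{r+1}}\ge\eta hI_{r+1}.$$
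The last inequality follows by integrating over the superlevel sets of $e^{-\eta V_{r+1}}$, which are down-sets. Thus $I_r\le|\Omega_\theta|(1+\eta h)^{-r}$.

Let $c=\operatorname{per}\Omega_\theta/|\Omega_\theta|$ and $0<\varepsilon<1$. By (5), the mean of $V_r$ over $\Omega_\theta$ is at most $rc$. By convexity, $V_r(\varepsilon z)\le V_r(0)+\varepsilon V_r(z)$. Restricting $I_r$ to $\varepsilon\Omega_\theta$ and applying Jensen's inequality gives
$$I_r\ge\varepsilon^k|\Omega_\theta|\exp\bigl(-\eta V_r(0)-\eta\varepsilon rc\bigr).$$
Consequently
$$\liminf_{r\to\infty} V_r(0)/r\ge\eta^{-1}\log(1+\eta h)-\varepsilon c.$$
Let $\varepsilon,\eta\to0$. ∎

Define the threshold
$$\Lambda_k(m)=\inf\{L>0:h_k(m,L)\le1\}.$$
The function $h_k$ is nonincreasing in each variable. It satisfies $h_k(m,L)\ge k/m$, with equality when $L\ge kg(m)$. It exceeds $1$ when $L<g(k)$, since $K_k(m,L)$ then lies in a cube of side less than $k$.

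Hence $\Lambda_k(m)=\infty$ for $m<k$. On $[k,N]$, the function $\Lambda_k$ is finite, nonincreasing and at least $g(k)$, and by Lemma 3 it is **convex**. It is also continuous there. At $m=k$ this uses the continuity of $h_k$ in the interior of its domain.

We record three facts.

- **(B1)** If a down-set $A\subseteq K_k(m,L)$ has $|A|>0$ and $\mu_k(A)\ge0$, then $m\ge k$ and $L\ge\Lambda_k(m)$.
- **(B2)** If $L\le\Lambda_k(m)$, then every down-set $A\subseteq K_k(m,L)$ has $\mu_k(A)\le0$.
- **(B3)** If $m>k$ and $L>\Lambda_k(m)$, then some down-set $A\subseteq K_k(m,L)$ has $\mu_k(A)>0$.

Fact (B1) follows from the definition, and (B2) from the continuity of $h_k$ in $L$. For (B3), the convex function $h_k(m,\cdot)$ equals $1$ at $\Lambda_k(m)$ and equals $k/m<1$ for large $L$.

## 4. The extremal down-sets

For $1\le j<n$, let $t_j$ minimize the convex function $g+\Lambda_j$ on $[j,N]$. For $0\le t\le N$ put
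$$\Gamma_j(t)=\min_{t\le s\le N}(g+\Lambda_j)(s)=(g+\Lambda_j)(\max\{t,t_j\}),\qquad \Psi_j=\Gamma_j-g .$$
Then $\Gamma_j$ is continuous and nondecreasing, and
$$\Lambda_j(N)\le\Psi_j\le\Lambda_j,\qquad\Psi_j=\Lambda_j\text{ on }[t_j,N].\tag{6}$$
Set $\Lambda_0=\Psi_0=0$ and $\Gamma_0=g$. For a vector $z$ with more than $j$ coordinates, define
$$U_j(z)=\Psi_j(z_{(j+1)})-\sum_{i\le j}g(z_{(i)}).$$
In particular $U_0=0$. For $j\ge1$, we will see that $U_j$ is the best utility obtainable from the offers $(j,q)$.

Fix $k,m,L$, and consider the list
$$U_0(z),\ \dots,\ U_{k-1}(z),\ L-G(z),$$
indexed by $0,\dots,k$. Partition $[0,m]^k$ into sets $R_0,\dots,R_k$ according to the largest index at which the list attains its maximum. Write
$$C_k(m,L)=R_k,\qquad D_k(m,L)=R_0 .$$
Explicitly, a point $z\in[0,m]^k$ lies in $C_k(m,L)$ if and only if
$$\Gamma_j(z_{(j+1)})+\sum_{i\ge j+2}g(z_{(i)})\le L\qquad\text{for all }0\le j<k.\tag{7}$$
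So $C_k(m,L)$ is a compact symmetric down-set contained in $K_k(m,L)$.

**Lemma 4.**

(a) For $1\le j<k$, every nonempty $j$-fibre of $R_j$ equals $C_j(t,\Psi_j(t))$.

(b) For $1\le j<k$, every nonempty $j$-fibre of $C_k(m,L)$ equals $C_j(t,L-G(w))$.

(c) Every down-set $A\subseteq K_k(m,L)$ satisfies $\mu_k(A\setminus C_k(m,L))\le0$.

*Proof.* Let $z=(v,w)$ with $v\in[0,t]^j$. For $i<j$ we have $U_i(z)=U_i(v)$. Each entry of the list with index at least $j$ equals $-G(v)$ plus a function of $w$. In particular, the entries with indices $j$ and $k$ are $\Psi_j(t)-G(v)$ and $L-G(w)-G(v)$. Comparisons among entries with index at least $j$ therefore depend only on $w$. This proves (a) and (b).

For (c), the set $A$ misses $R_0$, because $L-G\ge0$ on $A$. For $1\le j<k$, each $j$-fibre of $A\cap R_j$ is a down-set in $K_j(t,\Psi_j(t))$. It has nonpositive $\mu_j$-measure by (6) and (B2). Now apply (4). ∎

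**Lemma 5.** If a down-set $A\subseteq K_k(N,L)$ has $|A|>0$ and $\mu_k(A)\ge0$, then $L>\Gamma_{k-1}(0)$.

*Proof.* This is clear for $k=1$. Let $k\ge2$ and suppose that $L\le\Gamma_{k-1}(0)$. Then $L-g(t)\le\Lambda_{k-1}(t)$ for all $t$.

Apply (4) to $\mathbf 1_A$ with $j=k-1$. Every inner integral is nonpositive by (B2). Since $A$ contains a small cube at the origin, the inner integral for small $t$ equals $\mu_{k-1}([0,t]^{k-1})<0$. Thus $\mu_k(A)<0$, a contradiction. ∎

The next proposition is the core of the paper.

**Proposition 6.** Let $1\le k\le n$, $k<m\le N$ and $C=C_k(m,L)$.

(i) If $L>\Lambda_k(m)$, then $\mu_k(C)>0$.

(ii) If $L=\Lambda_k(m)$, then $|C|>0$ and $\mu_k(C)=0$.

(iii) If $L=\Lambda_k(m)$, then every symmetric down-set $B\subseteq C$ with $0<|B|<|C|$ has $\mu_k(B)<0$.

*Proof.* We use induction on $k$, assuming the proposition in all dimensions $1\le j<k$. For $k=1$ nothing is assumed.

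Call a set $A\subseteq K_k(m,L)$ *saturated* if it is a nonempty symmetric down-set, it is relatively open in $\mathbb R_+^k$, and
$$\mu_k(A)\ge0,\qquad \mu_j(A_w)\ge0\ \text{ for all }1\le j<k\text{ and almost all }w.$$

**Step 1. If $A$ is saturated, then $\mu_k(C\setminus A)\ge0$, with strict inequality if $|C\setminus A|>0$.**

Let $z^{[j]}$ be $z$ with its $j$ smallest coordinates replaced by zero. Since $z^{[k]}=0\in A$, the set $C\setminus A$ is the disjoint union of
$$E_j=\{z\in C:\ z^{[j]}\notin A,\ z^{[j+1]}\in A\},\qquad0\le j<k.$$
No point of $E_0$ has a zero coordinate, so $\mu_k(E_0)=|E_0|$.

Let $j\ge1$, and consider a nonempty $j$-fibre of $E_j$. Reorder $w$ as $(t,w')$ and put $L'=L-G(w')$. The conditions involving $A$ read
$$(0,t,w')\notin A,\qquad(0,0,w')\in A,$$
where the first $0$ lies in $\mathbb R^j$. They do not involve $v$. By Lemma 4(b), the fibre is therefore $C_j(t,L'-g(t))$. We claim that for almost all such $w$,
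$$t>j\qquad\text{and}\qquad g(t)+\Lambda_j(t)\le L'.\tag{8}$$
We prove this by bounding $g+\Lambda_j$ at a point on each side of $t$.

On the right, constraint $j$ in (7) says that $\Gamma_j(t)\le L'$. So $(g+\Lambda_j)(b^+)\le L'$ for some $b^+\ge t$.

On the left, write $\{s:(0,s,w')\in A\}=[0,b)$, where $0<b\le t$. For $s<b$, the section $A_{(s,w')}$ is nonempty and relatively open, so it has positive volume. If $v$ lies in this section, then symmetry and the down-set property give $(0,v_i,w')\in A$. Hence $v_i<b$ for each $i$, and
$$A_{(s,w')}\subseteq K_j(b,L'-g(s)).$$
For almost every $w'$, these sections have nonnegative $\mu_j$-measure for almost every $s$. Apply (B1) and let $s\uparrow b$. This gives $b\ge j$ and $(g+\Lambda_j)(b)\le L'$.

Since $b\le t\le b^+$ and $g+\Lambda_j$ is convex, (8) follows after discarding the null set where $t=j$. By induction, almost every $j$-fibre of $E_j$ has nonnegative $\mu_j$-measure. So $\mu_k(E_j)\ge0$ by (4).

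Moreover, the second inequality in (8) is an equality only for a null set of $w$. If $j\le k-2$, this is because $L'$ is strictly decreasing in each coordinate of $w'$. If $j=k-1$, then $L'=L>\min(g+\Lambda_j)$ by Lemma 5, and a convex function takes a value above its minimum at most twice. By (i) in dimension $j$, we get $\mu_k(E_j)>0$ whenever $|E_j|>0$. This completes Step 1.

**Step 2. A trimming operation.**

Fix $\varepsilon>0$. A *grid set* is a finite, possibly empty, union of boxes $\prod_i[0,a_i)$, where each $a_i$ is a positive integer multiple of $\varepsilon$.

The grid sets contained in a down-set $B\subseteq[0,N]^j$ form a finite family closed under union and intersection. Since $\mu_j$ is additive, the union of two maximizers of $\mu_j$ in this family is again a maximizer. Let $M(B)$ be the largest maximizer.

The map $M$ preserves inclusion. Indeed, if $B\subseteq B'$, then
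$$\mu_j(M(B)\cup M(B'))=\mu_j(M(B'))+\mu_j(M(B))-\mu_j(M(B)\cap M(B'))\ge\mu_j(M(B')),$$
so $M(B)\subseteq M(B')$.

The largest grid set in $B$ contains every $z\ge0$ with $z+\varepsilon\mathbf 1\in B$, and its perimeter is at most that of $B$. Hence
$$\mu_j(M(B))\ge\max\{0,\ \mu_j(B)-j\varepsilon N^{j-1}\}.\tag{9}$$

For a symmetric down-set $A\subseteq[0,N]^k$ and $1\le j<k$, put
$$A^*=\{(v,w):v\in M(A_w)\}.$$
This is a down-set contained in $A$, and it is a grid set if $A$ is. By Fubini's theorem,
$$\mu_k(A)=\int\mu_j(A_w)\,dw-\sum_{i>j}|\pi_iA|,$$
and likewise for $A^*$. Therefore
$$\mu_k(A^*)-\mu_k(A)\ge\int\bigl[\mu_j(M(A_w))-\mu_j(A_w)\bigr]\,dw.\tag{10}$$

**Step 3. Proof of (i).**

Let $A=M(K_k(m,L))$. By (B3) and (9), $\mu_k(A)>0$ when $\varepsilon$ is small. The set $A$ is symmetric because it is the largest maximizer.

Its sections are grid sets, so the integrand in (10) is nonnegative. The left side of (10) is nonpositive by maximality. So $\mu_j(A_w)=\mu_j(M(A_w))\ge0$ almost everywhere, and $A$ is saturated. By Lemma 4(c) and Step 1,
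$$\mu_k(C)=\mu_k(A)-\mu_k(A\setminus C)+\mu_k(C\setminus A)>0 .$$

**Step 4. Proof of (ii).**

For $L>\Lambda_k(m)$, part (i) and the Loomis–Whitney inequality [LW] give
$$|C|^{k-1}\le\prod_i|\pi_iC|\le(|C|/k)^k.$$
Thus $|C|\ge k^k$. As $L\downarrow\Lambda_k(m)$, the sets $C_k(m,L)$ decrease to $C_k(m,\Lambda_k(m))$. This limit therefore has positive volume and nonnegative $\mu_k$-measure. By (B2), its $\mu_k$-measure is zero.

**Step 5. Proof of (iii).**

Suppose that $\mu_k(B)\ge0$, and let $A$ be the interior of $B$ relative to $\mathbb R_+^k$. It has the same volume as $B$ and no larger perimeter. By (B2), $\mu_k(A)=0$ and $\mu_k(A^*)\le0$.

Insert (9) into (10) and let $\varepsilon\to0$. This shows that $\mu_j(A_w)\ge0$ almost everywhere, so $A$ is saturated. Step 1 now gives $\mu_k(C)=\mu_k(C\setminus A)>0$, contradicting (ii). ∎

Call the sets $C_j(t,\Lambda_j(t))$ with $j<t\le N$ *critical cells*. By Proposition 6(ii) and (B2), a critical cell has $\mu_j$-measure zero, and every down-set inside it has nonpositive $\mu_j$-measure.

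Proposition 6(ii), Lemma 5 and (6) also give
$$0=\Gamma_0(0)<\Lambda_1(N)\le\Gamma_1(0)<\Lambda_2(N)\le\dots\le\Gamma_{n-1}(0)<\Lambda_n(N).\tag{11}$$

**Lemma 7.** Suppose that $L\ge\Gamma_{k-1}(0)$. For $1\le j<k$, every nonempty $j$-fibre of $R_j$ is a critical cell. The set $R_0$ misses the coordinate hyperplanes. Consequently
$$m^{k-1}(m-k)-|D_k(m,L)|=\mu_k(C_k(m,L)).\tag{12}$$

*Proof.* On $R_j$, entry $j$ of the list strictly exceeds entry $j+1$. This says that $\Gamma_j(t)>\Psi_{j+1}(z_{(j+2)})$ if $j<k-1$, and that $\Gamma_j(t)>L$ if $j=k-1$. In both cases $\Gamma_j(t)>\Gamma_j(0)$, by (6), (11) and the hypothesis. Hence $t>t_j\ge j$ and $\Psi_j(t)=\Lambda_j(t)$. Lemma 4(a) gives the first claim.

If $z_{(1)}=0$, then entry $1$ of the list is nonnegative, so $z\notin R_0$.

Finally, $\mu_k([0,m]^k)=m^{k-1}(m-k)$, and $\mu_k(R_j)=0$ for $1\le j<k$ by (4). This proves (12). ∎

## 5. Proof of Theorem 1

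### Part (a): the prices

Let $k<m\le N$. The left side of (12) is nondecreasing in $L\in\mathbb R$. By Proposition 6, it is positive for $L>\Lambda_k(m)$ and zero at $L=\Lambda_k(m)$.

The interval $\Gamma_{k-1}(0)<L<\Lambda_k(m)$ is nonempty by (11). For such $L$, the set $C_k(m,L)$ contains a small cube by (7) and (11). So its $\mu_k$-measure is negative by (B1). It follows that, for every real $L$,
$$1-\frac km-\frac{|D_k(m,L)|}{m^k}\quad\text{has the same sign as}\quad L-\Lambda_k(m).\tag{13}$$

Next we show that, for $1\le j<n$,
$$\Psi_j(t)=\max_{0\le q\le1}\Bigl\{\min_{j\le m\le N}\bigl(\Lambda_j(m)+qg(m)\bigr)-qg(t)\Bigr\}.\tag{14}$$
Taking $m=\max\{t,t_j\}$ shows that the expression in braces is at most $\Psi_j(t)$. If $t\le t_j$, then $q=1$ gives equality.

Suppose that $t>t_j$. The function $\phi=\Lambda_j\circ g^{-1}$ is convex and nonincreasing, because $g^{-1}$ is concave and increasing. Also, $\phi(\xi)+\xi$ is nondecreasing for $\xi\ge g(t_j)$. So the left derivative of $\phi$ at $g(t)$ equals $-q$ for some $q\in[0,1]$, and this $q$ gives equality. This proves (14).

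We now show by induction on $k$ that (1) has the unique solution
$$P_k(s)=k-\Lambda_k(m),\qquad m=N(1-F(s)).\tag{15}$$
Here $g(m)=1-s$, and $m$ ranges over $(k,N]$.

Suppose that (15) holds for all $j<k$. By (2) and the continuity of $\Lambda_j$,
$$p_{j,q}=j+q-\min_{j\le m\le N}\bigl(\Lambda_j(m)+qg(m)\bigr).$$
A buyer taking the offer $(j,q)$ chooses her $j$ best items, and her next best item for the lottery. By (14), her best utility over $q$ is $U_j$.

In the $y$-coordinates, the auxiliary buyer is uniform on $[0,m]^k$. Buying all $k$ items at price $P$ gives her utility $k-P-G$. So she rejects every purchase exactly on $D_k(m,k-P)$. The right side of (1) is $k/m$, and (13) gives (15).

### Part (b): optimality

Take $k=n$, $m=N$ and $L=\Lambda_n(N)$. Letting the buyer choose from the menu is incentive compatible and individually rational. Her utility is
$$u^*=\max\{U_0,\dots,U_{n-1},\ \Lambda_n(N)-G\}.$$
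Let $u\in\mathcal U$ and $f=u-u^*$. By (3), it suffices to show that $\int_{R_j}f\,d\mu_n\ge0$ for every $j$.

On $R_0$ we have $f=u\ge0$, and $\mu_n$ is Lebesgue measure there by Lemma 7.

For $1\le j<n$, every nonempty $j$-fibre $C$ of $R_j$ is a critical cell. The set $R_n$ is itself a critical cell, and we treat it as a single fibre with $t=N$ and no variable $w$. On such a fibre,
$$f(v,w)=u(v,w)+G(v)-\Lambda_j(t).$$
This is nondecreasing in $v$, because $\partial u/\partial x_i\le1$. Its sublevel sets in $C$ are therefore down-sets. With $c=\max_Cf$,
$$\int_Cf\,d\mu_j=c\,\mu_j(C)-\int_{-\infty}^c\mu_j(C\cap\{f\le s\})\,ds\ge0.\tag{16}$$
Formula (4) completes the proof.

### Part (c): uniqueness

Suppose that $u\in\mathcal U$ is optimal. Then $f=0$ almost everywhere on $R_0$.

The average $\bar u$ of $u$ over all permutations of coordinates is also optimal. So equality holds in (16) for $\bar f=\bar u-u^*$ on almost every fibre $C$. The sublevel sets of $\bar f$ in $C$ are symmetric. By Proposition 6(iii), $\bar f$ is almost everywhere constant on $C$. By continuity, this constant is $\bar f(0,w)$.

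Now $\bar f$ is an average of functions that are nondecreasing on $C$, one of which is $f$. Hence $f(v,w)=f(0,w)$ for almost every $v\in C$.

Assume inductively that $f=0$ almost everywhere on $R_0\cup\dots\cup R_{j-1}$. Let $C$ be a nonempty fibre of $R_j$ over $w$. The set $[0,t]^j\setminus C$ is relatively open in the cube, and it is nonempty because $\mu_j([0,t]^j)>0$. For $v$ in this set, the point $(v,w)$ lies in $R_0\cup\dots\cup R_{j-1}$.

So for almost every such $w$, the continuous function $f(\cdot,w)$ on $[0,t]^j$ takes only the values $0$ and $f(0,w)$, and it does take the value $0$. It therefore vanishes identically. By induction and continuity, $u=u^*$. ∎

## 6. Proof of Theorem 2

Write $P_j=P_j(0)=j-\Lambda_j(N)$, with $P_0=0$. For $1\le j<n$ we have $p_{j,0}=P_j$. By (11), $P_j-P_{j-1}<1$. Also $P_j>0$ for $j\ge1$, since $\Lambda_j(N)\le jg(j)<j$.

**A bound on the lotteries.** We claim that, for $1\le j<n$,
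$$X_j-P_j\le U_j\le\max\bigl\{X_j-P_j,\ X_{j+1}-P_j-(P_j-P_{j-1})_+\bigr\}.\tag{17}$$
The lower bound follows from (6).

For the upper bound, define $b$ by $g(b)=1-(P_j-P_{j-1})_+$. On the critical cell $C_j(N,\Lambda_j(N))$, the last constraint in (7) gives
$$g(z_{(j)})\le\Lambda_j(N)-\Lambda_{j-1}(N)=1-(P_j-P_{j-1}).$$
So this cell lies in $[0,b]^j$, and (B1) gives $\Lambda_j(b)=\Lambda_j(N)$. Taking $s=\max\{t,b\}$ in the definition of $\Gamma_j$ yields
$$\Psi_j(t)\le\Lambda_j(N)+(g(b)-g(t))_+,$$
which is the upper bound in (17).

**A comparison.** Let $p$ be a nondecreasing submodular schedule with $p_0=0$, and let $1\le r\le n$. Assume that
$$P_j\ge p_j\ \text{ for }1\le j<r,\quad\text{with equality whenever }p_j<p_{j+1}.\tag{18}$$
We claim that, on $[0,1]^r$,
$$\max\{U_1,\dots,U_{r-1},X_r-p_r\}=\max_{1\le j\le r}(X_j-p_j).\tag{19}$$

Let $1\le j<r$. If $p_j<p_{j+1}$, then also $p_{j-1}<p_j$, so $P_j=p_j$ and $P_{j-1}=p_{j-1}$. Then (17) and submodularity give
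$$X_j-p_j\le U_j\le\max\{X_j-p_j,\ X_{j+1}-p_{j+1}\}.$$
If $p_j=p_{j+1}$, then $p_j=p_r$, and both $U_j$ and $X_j-p_j$ are at most $X_r-p_r$. This proves (19).

By (19), $Z_r(p)=N^{-r}|D_r(N,r-p_r)|$. So under assumption (18), statement (13) shows that
$$1-\frac rN-Z_r(p)\quad\text{has the same sign as}\quad P_r-p_r.\tag{20}$$

**Sufficiency.** Let $p$ be submodular and satisfy (S). Assumption (18) is vacuous for $r=1$. By (20) and induction, it holds for all $r\le n$, and $P_n=p_n$. Then (19) with $r=n$ shows that the schedule $p$ has utility function $u^*$. It is optimal by Theorem 1.

**Necessity.** Suppose that a deterministic mechanism is optimal. By uniqueness, $\nabla u^*\in\{0,1\}^n$ almost everywhere, in the $x$-coordinates. So offers with $0<q<1$ are almost never chosen. The offer $(j,1)$ is never chosen, because $p_{j,1}=j+1-\Gamma_j(0)>P_{j+1}$ by (11). By continuity,
$$u^*=\max_{0\le j\le n}(X_j-P_j)=\max_{0\le j\le n}(X_j-p_j),\qquad\text{where }p_j:=\min_{i\ge j}P_i .$$

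Suppose that $p_{j+1}-p_j>p_j-p_{j-1}$ for some $1\le j<n$. Then $p_j=P_j$, and we can choose $s,s'$ with
$$(P_j-P_{j-1})_+<s<s'<p_{j+1}-p_j<1 .$$
Put $t=g^{-1}(1-s')$ and $C=C_j(N,\Lambda_j(N))$.

At the value vector $(1,\dots,1,s',0,\dots,0)$ with $j$ ones, size $j$ is best. So
$$\Psi_j(t)=U_j\le u^*=\Lambda_j(N).$$
The same holds for slightly larger $s'$, whereas $\Psi_j>\Lambda_j(N)$ on $[0,t_j)$. Hence $t>t_j\ge j$ and $\Lambda_j(t)=\Lambda_j(N)$. It follows that $B=C\cap[0,t]^j$ is a critical cell. In particular, $|B|>0$ and $\mu_j(B)=0$.

At the value vector $(1,\dots,1,s,0,\dots,0)$ with $j-1$ ones, size $j$ is strictly better than every other size. So $X_j-P_j=u^*\ge U_i$ for all $i<j$, both at this vector and nearby. Thus $C$ contains a relative neighbourhood of $(0,\dots,0,g^{-1}(1-s))$. This point lies outside $[0,t]^j$, so $|B|<|C|$. This contradicts Proposition 6(iii).

Hence $p$ is submodular. By its definition, $p$ satisfies (18) for every $r$, and $p_n=P_n$. Now (20) gives (S). ∎

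## References

[BG+] D. Boob, Y. Gao, R. Peng, S. Sawlani, C. Tsourakakis, D. Wang, J. Wang, *Flowless: extracting densest subgraphs without flow computations*, Proceedings of The Web Conference (2020).

[CCS] A. Colesanti, P. Cuoghi, P. Salani, *Brunn–Minkowski inequalities for two functionals involving the p-Laplace operator*, Applicable Analysis 85 (2006).

[DDT] C. Daskalakis, A. Deckelbaum, C. Tzamos, *Strong duality for a multiple-good monopolist*, Econometrica 85 (2017).

[DF+] P. Dütting, Z. Feng, H. Narasimhan, D. Parkes, S. Ravindranath, *Optimal auctions through deep learning: advances in differentiable economics*, Journal of the ACM 71 (2024).

[GK1] Y. Giannakopoulos, E. Koutsoupias, *Duality and optimality of auctions for uniform distributions*, SIAM Journal on Computing 47 (2018), 121–165. arXiv:1404.2329.

[GK2] Y. Giannakopoulos, E. Koutsoupias, *Selling two goods optimally*, Information and Computation 261 (2018).

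[JKS] M. Joswig, M. Klimm, S. Spitz, *Generalized permutahedra and optimal auctions*, SIAM Journal on Applied Algebra and Geometry 6 (2022). arXiv:2108.00979.

[LW] L. Loomis, H. Whitney, *An inequality related to the isoperimetric inequality*, Bulletin of the AMS 55 (1949).

[MLS] N. Metya, O. Leong, Y. S. Soh, *Gradient flows over convex bodies for learning optimal regularizers*, arXiv preprint, November 2026.

[MV] A. Manelli, D. Vincent, *Bundling as an optimal selling mechanism for a multiple-good monopolist*, Journal of Economic Theory 127 (2006).

[My] R. Myerson, *Optimal auction design*, Mathematics of Operations Research 6 (1981).

[Pa] G. Pavlov, *Optimal mechanism for selling two goods*, B.E. Journal of Theoretical Economics 11 (2011).

[Ro] J.-C. Rochet, *The taxation principle and multi-time Hamilton–Jacobi equations*, Journal of Mathematical Economics 14 (1985).
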